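\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

\centerline{\Large\bf An explicit criterion for Hunt's hypothesis (H)}
\centerline{\Large\bf for multidimensional L\'evy processes}

\vskip 1cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract}\quad For a L\'evy process $X$ on $\R^n$, put
$$
D(t)=\inf_{\theta\in\R^n}E\big[1-e^{-|\la\theta,X_t\ra-1|}\big],
$$
and say that (T) holds if $\sum_jD(t_j)=\infty$ for some positive sequence with $t_{j+1}\le D(t_j)t_j$. First, we prove that (T) is necessary for Hunt's hypothesis (H), for every L\'evy process. Second, we prove that (T) is sufficient if $X$ has resolvent densities and the real part of its exponent is almost increasing along rays. If the L\'evy measure is radially monotone, then (H) and (T) are equivalent with no further assumption. This determines, in every dimension, which self-decomposable processes satisfy (H). Finally, we use the test to find planar processes with radially monotone L\'evy measures which violate (H), including some whose one-dimensional projections all satisfy it.

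\section{Introduction and main results}

A Markov process satisfies Hunt's hypothesis (H) if all its semipolar sets are polar. For processes in duality, (H) is equivalent to several basic principles of potential theory, such as the bounded maximum principle; see Blumenthal and Getoor \cite[Chapter VI]{BG68} and the survey \cite{HS21}. Getoor conjectured that a L\'evy process can violate (H) only in extremely nonsymmetric cases like uniform motion. Deciding which L\'evy processes satisfy (H) has since been a central problem of their potential theory (Bertoin \cite[p.~70]{B96}).

In what follows, $X$ is a L\'evy process on $\R^n$ with $E[e^{i\la z,X_t\ra}]=e^{-t\psi(z)}$, where
$$
\psi(z)=i\la a,z\ra+\frac12\la z,Az\ra+\int_{\R^n}\big(1-e^{i\la z,x\ra}+i\la z,x\ra1_{\{|x|<1\}}\big)\mu(dx).
$$
We write $P^x$ for the law of $x+X$, $m$ for Lebesgue measure, $P^m=\int P^x\,dx$, and $\sigma_B=\inf\{t>0:X_t\in B\}$. A nearly Borel set $B$ is \emph{thin} if $P^x(\sigma_B=0)=0$ for all $x$, \emph{polar} if $P^x(\sigma_B<\infty)=0$ for all $x$, and \emph{essentially polar} if $P^m(\sigma_B<\infty)=0$. The same names apply to subsets of such sets. A \emph{semipolar} set is a countable union of thin sets. We denote by (H$_m$) the statement that every semipolar set is essentially polar. Clearly (H) implies (H$_m$). The two are equivalent if $X$ has resolvent densities \cite[II.2.8 and II.3.2]{BG68}.

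We first review what is known. For $n=1$, the results of Kesten \cite{Ke69} and Bretagnolle \cite{Br71} settle the case where points are not polar. Kanda \cite{Ka76} and Forst \cite{F75} proved (H) for processes with bounded continuous transition densities and $|\im\psi|\le M(1+\re\psi)$. Rao \cite{R88} showed that (H) holds if $X$ has resolvent densities and
\begin{equation}\label{rao}
|\im\psi|\le(1+\re\psi)f(1+\re\psi),\qquad \int^\infty\frac{dr}{rf(r)}=\infty,
\end{equation}
for some increasing function $f$. Hu and Sun \cite{HS12} proved that a non-degenerate Gaussian part implies (H). When $\mu(\R^n\setminus\sqrt A\R^n)<\infty$, they characterized (H) by the solvability of a linear equation. Further necessary and sufficient conditions were given by Kanda \cite{Ka78}, Hu, Sun and Zhang \cite{HSZ15}, and Hu and Sun \cite{HS16}, but these have to be verified for every compact set or for every measure of finite energy. Recently, Sun \cite{S26a,S26b} constructed driftless subordinators which violate (H). His examples rely on arithmetic relations among the jump sizes, which make $\re\psi$ exceptionally small near certain frequencies.

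We solve the problem for processes which have no such resonances, in the following sense.

\medskip
\noindent (R)\quad There is a constant $C$ such that $\re\psi(rz)\le C(1+\re\psi(z))$ for all $z\in\R^n$ and $0\le r\le1$.
\medskip

\noindent The answer depends on a single function of one variable. For $t>0$, define
\begin{equation}\label{D}
D(t):=\inf_{\theta\in\R^n}E\big[1-e^{-|\la\theta,X_t\ra-1|}\big]
=\inf_{\theta\in\R^n}\frac1\pi\int_{\R}\frac{1-\re e^{-ir-t\psi(r\theta)}}{1+r^2}\,dr.
\end{equation}
Thus $D(t)$ is small when some projection of $X_t$ is nearly a nonzero constant. Taking $\theta=0$ gives $D\le1-e^{-1}$. We call a sequence of positive numbers $(t_j)$ \emph{admissible} if $t_{j+1}\le D(t_j)t_j$ for all $j$. Our test is the following.

\medskip
\noindent (T)\quad There is an admissible sequence $(t_j)$ with $\sum_jD(t_j)=\infty$.

\begin{thm}\label{t1}
Let $X$ be a L\'evy process on $\R^n$.
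\begin{itemize}
\item[(i)] If $X$ satisfies (H$_m$), then (T) holds.
\item[(ii)] If (R) and (T) hold, then $X$ satisfies (H$_m$).
\end{itemize}
In particular, if (R) holds and $X$ has resolvent densities, then $X$ satisfies (H) if and only if (T) holds.
\end{thm}

To state the second result, call a measure $\mu_0$ \emph{radially monotone} if
$$
\mu_0(B)=\int_{S^{n-1}}\Lambda(dv)\int_0^\infty1_B(rv)k_v(r)\,dr,
$$
where $\Lambda$ is a finite measure and $k_v(r)$ is jointly measurable and non-increasing in $r$.

\begin{thm}\label{t2}
Suppose that the restriction of $\mu$ to $\R^n\setminus\sqrt A\R^n$ equals $\mu'+\mu''$, where $\mu''$ is finite and $c\mu_0\le\mu'\le c^{-1}\mu_0$ for a radially monotone $\mu_0$ and some $c>0$. Then $X$ satisfies (H) if and only if (T) holds.
\end{thm}

\begin{rem}\label{r1}\rm
(i) Theorem \ref{t2} covers every self-decomposable process, by \cite[Theorem 15.10]{Sa99}. The drift, the Gaussian part and the angular measure $\Lambda$ are arbitrary, and no scaling property is assumed. The case $\mu'=0$ is the setting of \cite[Theorem 1.2]{HS12}.

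(ii) Put $h(z)=\la z,Az\ra+\int(\la z,x\ra^2\wedge1)\mu(dx)$. We always have $\re\psi\le2h$, and $h(z)$ is comparable to $\int_0^1\re\psi(rz)dr$. Hence (R) says exactly that $1+\re\psi$ and $1+h$ are comparable.

(iii) Condition (R) cannot be dropped from Theorem \ref{t1}(ii). Every driftless subordinator satisfies (T), as we check at the end of \S3.1, while those of \cite{S26a} violate (H$_m$). For processes without (R) we obtain only the necessary condition.
\end{rem}

The minimizing vector in (\ref{D}) may turn as $t\to0$. For this reason, Getoor's conjecture fails in the plane even for monotone L\'evy densities.

\begin{pro}\label{p1}
(i) If $X=(Y,Z)$ with independent L\'evy processes $Y$ and $Z$, then $D_X$ is comparable to $\min(D_Y,D_Z)$, with universal constants.

(ii) There are two independent driftless self-decomposable subordinators whose joint process violates (H).
\end{pro}

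For pairs built from resonant jumps, the failure of (H) for the joint process is due to Sun \cite[Theorem 1.3]{S26b}. Our last result gives an exact threshold in a family where Rao's theorem never applies.

\begin{pro}\label{p2}
Let $q>0$ and $\varphi_k=(\log k)^{-q}$. For $k\ge3$, let $C^k$ be independent compound Poisson processes of rate $2^k$ with jumps uniform on $[-2^{-k},2^{-k}]$, and put
$$
X_t=(t,0)+\sum_{k\ge3}C^k_t\,(\varphi_k,1).
$$
Then $X$ satisfies (H) if and only if $q\le1$. For every $q>0$, condition (\ref{rao}) fails, and every one-dimensional projection of $X$ satisfies (H).
\end{pro}

Hu and Sun \cite[Lemma 3.4]{HS18} proved that (H) passes from a process to its projections. Proposition \ref{p2} shows that the converse is false.

Section 2 collects facts on maximal inequalities, sequences of scales and energy. The proofs of the above results are in Section 3. There are two main steps. If (T) fails, a rank argument shows that boundedly many directions suffice on each of a sequence of long ranges of time scales. We join them to obtain a function which increases along the paths. If (H$_m$) fails, we use energy, in the tradition of Kanda and Rao, to build a translation invariant metric which is small on the fluctuations of $X_t$ but not on $X_t$ itself. Separation of convex sets then gives the vector $\theta$.

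\section{Maximal inequalities, sequences of scales and energy}

We write $F\lesssim G$ if $F\le CG$ with a constant $C$ which depends only on $X$ and on the measure $\nu$ fixed in \S2.3. We write $F\asymp G$ if $F\lesssim G\lesssim F$.

\subsection{Maximal inequalities}

For a real L\'evy process $\xi$, put $\|\xi\|_t=E[(|\xi_t|/t)\wedge1]$. For $\theta\in\R^n$, put $\xi^\theta_u=\la\theta,X_u\ra-u$. Replacing $\theta$ by $\theta/t$ in (\ref{D}), we get
$$
D(t)\asymp\inf_\theta\|\xi^\theta\|_t.
$$

Montgomery-Smith \cite{MS93} proved that the partial sums of i.i.d.\ random variables satisfy $P(\max_{j\le k}|S_j|>s)\le cP(|S_k|>s/c)$ for all $s>0$, with a universal constant $c$. By right continuity the same holds for $\xi$. Integration in $s$ gives
\begin{equation}\label{max}
E\Big[\Big(\sup_{u\le8t}|\xi_u|/t\Big)\wedge1\Big]\lesssim\|\xi\|_t,\qquad E|\xi_u|\lesssim E|\xi_t|\quad(u\le t).
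\end{equation}
If $\xi$ is integrable, then $\xi_u/u$ is a reverse martingale. Hence $E|\xi_u|/u$ is non-increasing in $u$, and
\begin{equation}\label{rev}
P\Big(\sup_{u\ge s}|\xi_u|/u>1/4\Big)\le4E|\xi_s|/s.
\end{equation}
Finally, suppose that the jumps of $\xi$ are bounded by $t$ and that $\|\xi\|_t$ is below a suitable universal constant. Then
\begin{equation}\label{L1}
E|\xi_t|/t\lesssim\|\xi\|_t.
\end{equation}
Indeed, $\beta:=P(\sup_{u\le t}|\xi_u|>t)\lesssim\|\xi\|_t$ by (\ref{max}), and the strong Markov property gives $P(\sup_{u\le t}|\xi_u|>2it)\le\beta^i$ for $i\ge1$.

\subsection{Sequences of scales}

Admissible sequences decrease at least geometrically, and their subsequences are admissible.

\begin{lem}\label{sel}
(i) Suppose that $\inf_jl_j>0$, $x_{j+1}\ge x_j+l_j$ and $\sum_je^{-l_j}=\infty$. For every $C\ge1$ there is a set $J$ of indices such that $\sum_{j\in J}e^{-l_j}=\infty$ and the intervals $[x_j-Cl_j,x_j+Cl_j]$, $j\in J$, are disjoint.

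(ii) If the functions $D$ and $D'$ of two L\'evy processes satisfy $|D(t)-D'(t)|=O(t)$, then (T) holds for both processes or for neither.
\end{lem}

\pf (i) If $l_j\not\to\infty$, take a sparse subsequence on which $l_j$ is bounded. Otherwise, go through the indices in order of increasing $l_j$, and keep an index if its interval misses those already kept. Each index $j$ can be assigned to a kept index $i$ with $l_i\le l_j$ and $|x_i-x_j|\le2Cl_j$.

Fix $i$ and an integer $p\ge0$. The points $x_j$ assigned to $i$ with $l_i+p\le l_j<l_i+p+1$ are $(l_i+p)$-separated and lie within $2C(l_i+p+1)$ of $x_i$. Their number is therefore bounded independently of $i$ and $p$. So the sum of $e^{-l_j}$ over the indices assigned to $i$ is at most a constant times $e^{-l_i}$.

(ii) Let $(t_j)$ be as in (T) for $D$. Remove the terms with $D(t_j)\le\sqrt{t_j}$, whose contribution is finite. After removing finitely many more terms and renumbering, we have $D'(t_j)\ge D(t_j)/2$. Also $t_{j+3}\le(1-e^{-1})^2D(t_j)t_j\le D'(t_j)t_j$. Hence one of the three subsequences formed by every third term verifies (T) for $D'$.\eop

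\subsection{Energy}

For a finite measure $\nu$, put $\sigma_\nu(dz)=(2\pi)^{-n}|\hat\nu(z)|^2dz$. For $\lambda>0$, put
$$
K_\lambda=\re\frac1{\lambda+\psi},\qquad I_\lambda(\nu)=\int K_\lambda\,d\sigma_\nu,\qquad N_\lambda(\nu)=\int\frac{\re\psi}{|\lambda+\psi|^2}\,d\sigma_\nu.
$$
Then $I_\lambda-N_\lambda=\int\lambda|\lambda+\psi|^{-2}d\sigma_\nu$. We identify a function $f\ge0$ with the measure $f\,dx$. Let $(P_u)$ and $(U^\lambda)$ be the semigroup and the resolvent of $X$. If $0\le f\in L^1\cap L^2$, then $I_\lambda(f)=\int_0^\infty e^{-\lambda u}(f,P_uf)\,du$, where $(\cdot,\cdot)$ is the inner product of $L^2(m)$. By Gaussian smoothing and monotone convergence, $I_\lambda(\nu)$ is therefore non-increasing in $\lambda$ for every $\nu$. So is $N_\lambda(\nu)$.

For $p\ge\lambda$ we have $K_p-K_\lambda\le p|p+\psi|^{-2}$. Hence, if $I_1(\nu)<\infty$ and $g\ge0$ is bounded,
\begin{equation}\label{star}
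\int(1-g)(K_\lambda-K_p)\,d\sigma_\nu\le I_\lambda-I_p+\int\frac{g\,p}{|p+\psi|^2}\,d\sigma_\nu.
\end{equation}

For processes with resolvent densities, the next lemma follows from Rao \cite{R88} and Hu, Sun and Zhang \cite[Theorem 5.1]{HSZ15}. We give a proof which needs no densities.

\begin{lem}\label{meas}
If (H$_m$) fails, then there is a finite measure $\nu$ with $I_1(\nu)<\infty$ and $I_\lambda(\nu)\ge1$ for all $\lambda>0$.
\end{lem}

\pf Some nearly Borel thin set $B$ is not essentially polar. It is the union of the nearly Borel sets $\{x\in B:E^x[e^{-\sigma_B}]\le1-1/j\}$. By the approximation of hitting times with compact subsets \cite[I.10.19]{BG68}, there are a compact thin set $K$ and $\gamma<1$ such that $P^m(\sigma_K<\infty)>0$ and $E^x[e^{-\sigma_K}]\le\gamma$ on $K$.

By the strong Markov property, the positive times at which $X$ is in $K$ form a discrete set $T_1<T_2<\cdots$. Moreover, the first two moments of $\sum_ie^{-T_i}$ under $P^x$ are at most a constant times $E^x[e^{-\sigma_K}]$. This function of $x$ is integrable, since it is bounded by a multiple of $U^11_{K'}$, where $K'$ is the $1$-neighborhood of $K$. Also $m(K)=\int U^11_K\,dm=0$.

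For a Borel set $G\subset K$, put
$$
L_t(G)=\int\#\{u\in(0,t]:x+X_u\in G\}\,dx.
$$
This process is increasing and integrable. It has stationary independent increments, by translation invariance of $dx$. It is continuous, since its jump at time $t$ is $m(G-X_t)=0$. Hence $L_t(G)=t\nu(G)$ a.s., where $\nu(G):=E[L_1(G)]$ defines a finite nonzero measure on $K$.

Put $Z_\lambda(x)=\sum_{u>0}e^{-\lambda u}1_K(x+X_u)$. It follows that, a.s.,
$$
\int e^{i\la z,x\ra}Z_\lambda(x)\,dx=\hat\nu(z)\int_0^\infty e^{-\lambda u}e^{-i\la z,X_u\ra}du.
$$
The last integral has mean square $K_\lambda(z)/\lambda$. By Plancherel's theorem, $I_\lambda(\nu)=\lambda E\int Z_\lambda^2\,dx$. This is finite for $\lambda=1$. Since $Z_\lambda^2\ge Z_{2\lambda}$, it is at least $\nu(K)/2$ for every $\lambda$. It remains to multiply $\nu$ by a constant.\eop

We now localize the energy of $\nu$ near a given time scale.

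\begin{lem}\label{loc}
If (H$_m$) fails, then there are constants $\lambda_0\ge1$ and $\eta_0\in(0,1/2]$ and a bounded non-increasing function $\Phi$ on $[1,\infty)$ with the following property. Let $0<\eta\le\eta_0$, $\lambda=\eta/t\ge\lambda_0$ and $p=\lambda+1/t$. Then there is a bounded, continuous, integrable function $f>0$ with $I_\lambda(f)=1$ and
$$
I_\lambda(f)-I_p(f)+N_\lambda(f)\lesssim\Phi(\eta/t)-\Phi\big(2/(\eta t)\big)+\sqrt\eta.
$$
\end{lem}

\pf Take $\nu$ from Lemma \ref{meas}. Write $\sigma$, $I_s$, $N_s$ for the quantities belonging to $\nu$, and put $\Phi(s)=I_s+N_s$. Let $r=p/\eta$ and $w=r^2/|r+\psi|^2$. Note that $2\lambda\le r\le2/(\eta t)$.

Let $1\le s\le p$ and $L=\sqrt{rp}$. On $\{|\psi|\le L\}$ we have $1-w\le2|\psi|/r\le2\sqrt\eta$. On $\{|\psi|>L\}$ we have $s|s+\psi|^{-2}\le4\sqrt\eta\,L|L+\psi|^{-2}$. Hence
\begin{equation}\label{cut}
\int(1-w)\frac{s}{|s+\psi|^2}\,d\sigma\le6\sqrt\eta\,I_1.
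\end{equation}
By (\ref{star}) and (\ref{cut}),
$$
\int w(K_\lambda-K_p)\,d\sigma\le I_\lambda-I_r+6\sqrt\eta\,I_1.
$$
Since $|r+\psi|^2-|\lambda+\psi|^2\ge3r^2/4$, we also have
$$
\int w\frac{\re\psi}{|\lambda+\psi|^2}\,d\sigma\le\frac43(N_\lambda-N_r).
$$
Furthermore, $N_\lambda\to0$ as $\lambda\to\infty$ by dominated convergence. So (\ref{cut}) gives
$$
\int wK_\lambda\,d\sigma\ge I_\lambda-N_\lambda-6\sqrt\eta\,I_1\ge1/2
$$
for suitable $\lambda_0$ and $\eta_0$.

Let $\gamma_\delta$ be the centered Gaussian density with covariance $\delta$ times the identity. The function $f_\delta=rU^r(\nu*\gamma_\delta)$ has $\sigma_{f_\delta}=e^{-\delta|z|^2}w\sigma$. For small $\delta$, a multiple of $f_\delta$ has the required properties.\eop

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{t1}(i)}

The first step shows that a range of scales on which $D$ is small needs at most $n+2$ directions.

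\begin{lem}\label{win}
There is an integer $l_0\ge1$ with the following property. Let $k_0\ge l\ge l_0$ be integers, and suppose that $D(e^{-k})<e^{-l}$ for all integers $k\in[k_0,k_0+l]$. Then there are integers $k_0=q_0<\cdots<q_M=k_0+l$ with $M\le n+2$, and vectors $\theta_1,\dots,\theta_M$, such that for each $i$, with $s=e^{-q_i}$, $t=e^{-q_{i-1}}$ and $\xi=\xi^{\theta_i}$,
\begin{equation}\label{good}
\|\xi\|_s+\|\xi\|_t+P\big(|\xi_u|>u/4\ \mbox{for some}\ u\in[s,8t]\big)\lesssim e^{-l}.
\end{equation}
\end{lem}

\pf Put $b=e^{-l}$, $k_1=k_0+l$ and $u_k=e^{-k}$. We take $l_0$ large, so that $b$ is small. For $k_0\le k\le k_1$, choose $\theta^k$ with $\|\xi^{\theta^k}\|_{u_k}\lesssim b$. By (\ref{max}), the probability that $\xi^{\theta^k}$ has a jump of size greater than $u_k$ by time $u_k$ is $\lesssim b$. Hence $\mu(|\la\theta^k,x\ra|>u_k)\lesssim b/u_k$. Since $u_k\le b$, the increasing sets
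$$
\Delta_k=\{|x|>1\}\cup\bigcup_{i=k_0}^k\{x:|\la\theta^i,x\ra|>u_i\}
$$
satisfy $\mu(\Delta_k)\lesssim b/u_k$. In particular, $u_k\mu(\Delta_{k_1})\lesssim1$ for all $k\in[k_0,k_1]$.

Let $X^k$ be $X$ minus the sum of its jumps in $\Delta_k$. For $v=(\theta,\tau)\in\R^{n+1}$, define the seminorms
$$
U_k(v)=\int_{\Delta_{k_1}\setminus\Delta_k}|\la\theta,x\ra|\,\mu(dx),\qquad V_k(v)=u_k^{-1}E\big|\la\theta,X^{k_1}_{u_k}\ra-\tau u_k\big|.
$$
Then $U_k$ is non-increasing in $k$, and $V_k$ is non-decreasing in $k$. By (\ref{max}), $V_{k+1}\lesssim V_k$. We claim that $v^k=(\theta^k,1)$ satisfies
\begin{equation}\label{UV}
U_k(v^k)+V_k(v^k)\lesssim b.
\end{equation}
The process $\xi'_u=\la\theta^k,X^k_u\ra-u$ has jumps bounded by $u_k$, and $\|\xi'\|_{u_k}\lesssim b$. So $E|\xi'_{u_k}|\lesssim bu_k$ by (\ref{L1}). Now $X^k-X^{k_1}$ is a compound Poisson process independent of $X^{k_1}$, and its expected number of jumps by time $u_k$ is bounded. Restricting the expectation to the event of no such jump gives $V_k(v^k)\lesssim b$. Restricting it to the event of exactly one jump gives
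$$
u_kU_k(v^k)\lesssim E|\xi'_{u_k}|+u_kV_k(v^k)\lesssim bu_k.
$$
This proves (\ref{UV}).

Let $L$ be a large constant. Call a pair $k'<k''$ \emph{bad} if $U_{k'}(v)+V_{k''}(v)>Lb$ for every $v$ whose last coordinate is $1$. Starting from $q_0=k_0$, let $q_i$ be the least $k''\le k_1$ for which $(q_{i-1},k'')$ is bad. If there is none, put $q_i=k_1$. We stop on reaching $q_M=k_1$. All pairs $(q_{i-1},q_i)$ are bad, except possibly the last.

Suppose that the first $n+2$ pairs are bad. Regard the last coordinate $\tau$ as a linear functional. For these $i$ we have $|\tau|\le(U_{q_{i-1}}+V_{q_i})/(Lb)$. By the Hahn--Banach theorem, $\tau=a_i+c_i$, where $a_i$ and $c_i$ are linear functionals with
$$
|a_i|\le U_{q_{i-1}}/(Lb),\qquad|c_i|\le V_{q_i}/(Lb).
$$
By (\ref{UV}) and the monotonicity of $U_k$ and $V_k$,
$$
|a_i(v^{q_j})|\lesssim1/L\quad(i>j),\qquad|a_i(v^{q_j})-1|\lesssim1/L\quad(i\le j).
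$$
If $L$ is large, the matrix $(a_i(v^{q_j}))_{i,j=1}^{n+2}$ is thus close to a triangular matrix of ones, and is invertible. But its rank is at most $n+1$. Hence $M\le n+2$. We now fix $L$.

For each $i$, either $q_i-1=q_{i-1}$ or the pair $(q_{i-1},q_i-1)$ is not bad. Using (\ref{UV}) in the first case, and $V_{q_i}\lesssim V_{q_i-1}$ in both, we find $v=(\theta_i,1)$ with $U_{q_{i-1}}(v)+V_{q_i}(v)\lesssim b$. By the triangle inequality, $\xi^\circ_u=\la\theta_i,X^{q_{i-1}}_u\ra-u$ satisfies $E|\xi^\circ_s|/s\lesssim b$. Moreover, $\xi^\circ=\xi^{\theta_i}$ on $[0,8t]$ outside an event of probability at most $8t\mu(\Delta_{q_{i-1}})\lesssim b$. Now (\ref{good}) follows from (\ref{rev}) and the monotonicity of $E|\xi^\circ_u|/u$.\eop

Suppose that (T) fails. We will show that (H$_m$) fails.

\medskip
\noindent{\it Step 1: choice of scales.} We have $D(t)\to0$ as $t\to0$, since otherwise a sparse sequence would verify (T). Start with a large integer $k_1$. Given $k_j$, let $l_j$ be the largest integer $l\le k_j$ such that $D(e^{-k})<e^{-l}$ for all integers $k\in[k_j,k_j+l]$, and put $k_{j+1}=k_j+l_j$. Then $l_j\ge l_0$ for all $j$.

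We claim that $\sum_je^{-l_j}<\infty$. The indices with $l_j=k_j$ contribute a finite amount. For each other index there is $k_j'\in[k_j,k_j+l_j+1]$ with $D(e^{-k_j'})\ge e^{-l_j-1}$. If the sum over these indices diverged, we could apply Lemma \ref{sel}(i) to them with $x_j=k_j$ and $C=4$. Since $k_j'+l_j+1\le k_j+4l_j$, the selected times $e^{-k_j'}$ would be admissible and would verify (T). This proves the claim.

Apply Lemma \ref{win} to each interval $[k_j,k_{j+1}]$ and list all the pieces in order. We obtain times $t_j$ with $t_{j+1}\le t_j/e$, vectors $\theta_j$ and summable numbers $b_j$ such that $\xi^j:=\xi^{\theta_j}$ satisfies
\begin{equation}\label{seq}
\|\xi^j\|_{t_j}+\|\xi^j\|_{t_{j+1}}+P\big(|\xi^j_u|>u/4\ \mbox{for some}\ u\in[t_{j+1},8t_j]\big)\le b_j.
\end{equation}
By discarding initial terms we may make $\sum_jb_j$ as small as we wish.

\medskip
\noindent{\it Step 2: a function which increases along paths.} Let $\omega_2,\omega_3,\dots$ be independent uniform variables on $[0,1)$, independent of $X$. With $\{\cdot\}$ denoting the fractional part, define
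$$
F(x)=\la\theta_1,x\ra+\sum_{j\ge2}t_j\Big\{\frac{\la\theta_j-\theta_{j-1},x\ra}{t_j}+\omega_j\Big\}.
$$
Fix $x$ and consider the path $x+X_u$. The probability that the integer part of the $j$-th argument changes during $[0,8t_j]$ is at most
$$
2E\Big[\Big(\sup_{u\le8t_j}|\xi^j_u-\xi^{j-1}_u|/t_j\Big)\wedge1\Big]\lesssim b_j+b_{j-1},
$$
by (\ref{max}) and (\ref{seq}). So, with probability at least $1/2$, no such change occurs for any $j$, and none of the events in (\ref{seq}) occurs.

In that case, let $0<u\le t_1$ and choose $j$ with $8t_{j+1}<u\le8t_j$. The increments of the first $j$ terms of $F$ add up to $\la\theta_j,X_u\ra\ge3u/4$. The other terms change by at most $\sum_{i>j}t_i\le2t_{j+1}\le u/4$. Thus $F(x+X_u)-F(x)\ge u/2$.

By Fubini's theorem, we can fix $(\omega_j)$ and a compact set $\Gamma$ with $m(\Gamma)>0$ such that the event
$$
G=\big\{F(X_u)-F(X_0)\ge u/2\ \mbox{for all}\ u\in(0,t_1]\big\}
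$$
has $P^x(G)>0$ for every $x\in\Gamma$.

\medskip
\noindent{\it Step 3: a semipolar set.} Put $\Gamma_y=\Gamma\cap\{F=y\}$ for $y\in\R$. By Blumenthal's zero-one law, no point of $\Gamma_y$ is regular for $\Gamma_y$. Hence $\Gamma_y$ is semipolar \cite[II.3.3]{BG68}.

Let $H$ be the set of $u\in(0,t_1]$ such that $X_u\in\Gamma$ and $G$ occurs for the path shifted by $u$. By the Markov property and the invariance of $m$, its Lebesgue measure satisfies
$$
E^m|H|=t_1\int_\Gamma P^x(G)\,dx>0.
$$
For $u<v$ in $H$ we have $F(X_v)-F(X_u)\ge(v-u)/2$. So the image of $H$ under $u\mapsto F(X_u)$ has outer measure at least $|H|/2$, and $\Gamma_y$ is hit for every $y$ in this image. The set of pairs ($y$, path) for which $\Gamma_y$ is hit is analytic, so Fubini's theorem applies. It gives $\int P^m(\sigma_{\Gamma_y}<\infty)\,dy>0$. Therefore some $\Gamma_y$ is not essentially polar.\eop

We can now justify Remark \ref{r1}(iii). Suppose that $n=1$ and that (T) fails. By (\ref{seq}), both $\theta_jX_{t_j}/t_j$ and $\theta_{j-1}X_{t_j}/t_j$ are within $O(b_j+b_{j-1})$ of $1$ on an event of positive probability. Hence $\sum_j|\theta_j/\theta_{j-1}-1|<\infty$, so $\theta_j$ has a nonzero limit. Then $X_{t_j}/t_j$ tends in probability to a nonzero constant. This is impossible for a driftless subordinator, for which $X_t/t\to0$ as $t\to0$.

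\subsection{Proof of Theorem \ref{t1}(ii)}

The main step is the following inequality at a single scale.

\begin{lem}\label{key}
Assume (R). Let $t,\eta\in(0,1]$, $\lambda=\eta/t$ and $p=\lambda+1/t$. Let $f>0$ be bounded, continuous and integrable, with $I_\lambda(f)=1$. Put $\kappa=I_\lambda(f)-I_p(f)+N_\lambda(f)$. Then
$$
D(t)\lesssim\varepsilon:=\kappa+\sqrt\eta+\sqrt t.
$$
\end{lem}

\pf We may assume that $\varepsilon$ is small. Write $\sigma=\sigma_f$. We will use repeatedly that $tp\le2$, $I_p\le1$ and $N_p\le N_\lambda\le\kappa$.

\medskip
\noindent{\it Step 1: an invariant pseudometric.} For $x\in\R^n$, define a random measure on $[0,\infty)$ by
$$
M^x(du)=e^{-\lambda u}f(x+X_u)\,du.
$$
Let $Z^x$ be its total mass. Put $\pi^x=M^x/Z^x$ and $Q(x)=E[Z^x]=U^\lambda f(x)$. For an even function $0\le k\le1$, the Markov property and Plancherel's theorem give
\begin{equation}\label{corr}
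\begin{split}
S(k,y)&:=\lambda E\int dx\iint k(u-v)\,M^x(du)M^{x+y}(dv)\\
&=\int_0^\infty k(w)e^{-\lambda w}\int\cos\la z,y\ra\,\re e^{-w\psi(z)}\,\sigma(dz)\,dw.
\end{split}
\end{equation}
In particular, $\lambda E\int(Z^x)^2dx=I_\lambda=1$. Since $\lambda\|Q\|_2^2=1-N_\lambda$, we get
\begin{equation}\label{var}
\lambda E\int(Z^x-Q(x))^2dx=N_\lambda\le\kappa.
\end{equation}

Let $\phi_x(u)=\pi^x([u,u+t])/t$ for $u\in\R$. This is a probability density bounded by $1/t$. Define
$$
d(y)=\lambda E\int\big\|Q(x)^2\phi_x-Q(x+y)^2\phi_{x+y}\big\|_{L^1(\R)}\,dx.
$$
This is the $L^1$ distance between a fixed integrable function of $(x,u)$ and the path, and its translate by $y$. Hence $d$ is continuous, even and subadditive, and $d(0)=0$.

To estimate $d$, put $q(x,y)=Q(x)\wedge Q(x+y)$ and
\begin{align*}
B(y)&=\lambda\int|Q(x)^2-Q(x+y)^2|\,dx,\\
\tilde S(k,y)&=\lambda E\int q(x,y)^2\iint k(u-v)\,\pi^x(du)\pi^{x+y}(dv)\,dx.
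\end{align*}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{B}
B(y)^2\le8\int(1-\cos\la z,y\ra)\frac{\lambda}{|\lambda+\psi|^2}\,\sigma(dz).
\end{equation}
If $Z^x\ge Q(x)/2$ and $Z^{x+y}\ge Q(x+y)/2$, then $q^2\le4Z^xZ^{x+y}$. Otherwise, $q^2\le4(Z^x-Q(x))^2+4(Z^{x+y}-Q(x+y))^2$. So (\ref{var}) gives
\begin{equation}\label{tS}
\tilde S(k,y)\le4S(k,y)+8\kappa.
\end{equation}

Let $k_1(w)=1-e^{-|w|/t}$ and $k_2(w)=(1-|w|/t)^+$. Then $1-k_2\le2k_1$, and
\begin{align*}
\|\phi_x-\phi_{x+y}\|_1&\le2\iint(1-k_2(u-v))\,\pi^x(du)\pi^{x+y}(dv),\\
t\int\phi_x\phi_{x+y}\,du&=\iint k_2(u-v)\,\pi^x(du)\pi^{x+y}(dv).
\end{align*}
The first relation bounds $d$ from above. For a lower bound, integrate $Q(x)^2\phi_x-Q(x+y)^2\phi_{x+y}$ against $t\phi_x\in[0,1]$ and use the second. We obtain
\begin{align}
d(y)&\le B(y)+4\tilde S(k_1,y),\label{up}\\
d(y)&\ge1-\kappa-2\tilde S(k_1,0)-B(y)-\tilde S(k_2,y).\label{low}
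\end{align}
Since $k_1(w)e^{-\lambda w}=e^{-\lambda w}-e^{-pw}$ for $w\ge0$, (\ref{corr}) and (\ref{star}) yield
\begin{equation}\label{S1}
S(k_1,y)\le\kappa+\int(1-\cos\la z,y\ra)\frac{p}{|p+\psi|^2}\,\sigma(dz).
\end{equation}

\medskip
\noindent{\it Step 2: $d$ is small on the fluctuations.} Let $\bar X$ be an independent copy of $X$, let $\tau\in[t,2t]$, and put $Y=X_\tau-\bar X_\tau$. For $0\le r\le1$, condition (R) gives
$$
E[1-\cos\la z,rY\ra]=1-e^{-2\tau\re\psi(rz)}\lesssim t(1+\re\psi(z)).
$$
This is the only use of (R). By (\ref{B}), $E[B(rY)^2]\lesssim t+t\lambda N_\lambda\le t+\eta$. By (\ref{S1}), $E[S(k_1,rY)]\lesssim\kappa+t+tpN_p\lesssim\kappa+t$. Put $\bar d(y)=\int_0^1d(ry)\,dr$. Then (\ref{tS}) and (\ref{up}) give
\begin{equation}\label{fl}
E\big[\bar d(X_\tau-\bar X_\tau)\big]\lesssim\varepsilon.
\end{equation}

\medskip
\noindent{\it Step 3: $d$ is large on $X_\tau$.} We estimate the terms in (\ref{low}) at $y=\bar X_\tau$. First, $\tilde S(k_1,0)\lesssim\kappa$ by (\ref{tS}) and (\ref{S1}). Next, note that
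$$
1-\re e^{-\tau\psi}\lesssim t\re\psi+(t^2|\psi|^2\wedge1),\qquad\frac{t|\psi|\wedge1}{|\lambda+\psi|}\le\frac3{|p+\psi|}.
$$
So (\ref{B}) gives $E[B(\bar X_\tau)^2]\lesssim t\lambda N_\lambda+(\lambda/p)I_p\lesssim\eta$.

For the last term, put $c(v,u)=(P_vf,P_uf)\ge0$. For $v,s\ge0$ we have
$$
c(v,v+s)=\int e^{-2v\re\psi}\,\re e^{-s\psi}\,d\sigma.
$$
Since $E\cos\la z,\bar X_\tau\ra=\re e^{-\tau\psi(z)}$, (\ref{corr}) implies
$$
E[S(k_2,\bar X_\tau)]\le\frac12\int_0^t(1-w/t)\big[c(0,\tau+w)+c(w,\tau)\big]dw.
$$
The first summand contributes at most $\int_t^{3t}c(0,u)\,du\lesssim I_\lambda-I_p\le\kappa$. For the second, average over $\tau\in[t,2t]$ and substitute $s=\tau-w\in[t-w,2t]$. On this range, $1-w/t\le(s/t)\wedge1\lesssim e^{-\lambda s}-e^{-ps}$. The average is therefore at most a constant times
$$
\frac2t\int_0^\infty\!\!\int_0^\infty e^{-2w/t}(e^{-\lambda s}-e^{-ps})\,c(w,w+s)\,ds\,dw=\int\frac{K_\lambda-K_p}{1+t\re\psi}\,d\sigma.
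$$
By (\ref{star}), this is at most $I_\lambda-I_p+tpN_p\le2\kappa$. Combining these estimates with (\ref{tS}) and (\ref{low}), we get
\begin{equation}\label{dr}
\frac1t\int_t^{2t}E\big[(1-d(\bar X_\tau))^+\big]d\tau\lesssim\varepsilon.
\end{equation}

By (\ref{fl}), (\ref{dr}) and Fubini's theorem, there are $\tau\in[t,2t]$ and $y_0\in\R^n$ such that
\begin{equation}\label{y0}
d(y_0)\ge1/2,\qquad E\big[\bar d(X_\tau-y_0)\big]\lesssim\varepsilon.
\end{equation}

\medskip
\noindent{\it Step 4: separation.} For $r_0\in[0,1]$, average the inequality $d(r_0y)\le d(ry)+d((r_0-r)y)$ over $r\in[0,1]$. This gives $d(r_0y)\le3\bar d(y)$. Put $c_0=1/(4n+4)$ and
$$
\mathcal C=\{y:d(ry)\le c_0\ \mbox{for all}\ |r|\le1\}.
$$
By Carath\'eodory's theorem, subadditivity and continuity, $d\le1/4$ on the closed convex hull of the symmetric set $\mathcal C$. So $y_0$ lies outside this hull. Hence there is $\theta$ with $\la\theta,y_0\ra=1$ and $|\la\theta,y\ra|\le1$ on $\mathcal C$.

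If $l$ is a positive integer with $3l\bar d(y)\le c_0$, then $ly\in\mathcal C$, and so $|\la\theta,y\ra|\le1/l$. Consequently,
$$
|\la\theta,y\ra|\wedge1\le6\bar d(y)/c_0\qquad\mbox{for all}\ y\in\R^n.
$$
By (\ref{y0}), $E[|\la\theta,X_\tau\ra-1|\wedge1]\lesssim\varepsilon$, that is, $\|\xi^{\tau\theta}\|_\tau\lesssim\varepsilon$. Since $t\le\tau\le2t$, (\ref{max}) gives $\|\xi^{\tau\theta}\|_t\lesssim\varepsilon$. Therefore $D(t)\lesssim\varepsilon$.\eop

We now complete the proof. Assume (R) and (T), and suppose that (H$_m$) fails. Let $(t_j)$ be as in (T). The terms with $D(t_j)\le t_j^{1/4}$ have a finite sum, so we may assume that there are none. Put $\eta_j=\delta D(t_j)^2$, where $\delta\in(0,\eta_0]$ is a small constant. Then $\eta_j/t_j\ge\delta t_j^{-1/2}\to\infty$. By Lemmas \ref{loc} and \ref{key}, for large $j$,
$$
D(t_j)\lesssim\Phi(\eta_j/t_j)-\Phi\big(2/(\eta_jt_j)\big)+\sqrt\delta\,D(t_j)+\sqrt{t_j}.
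$$
If $\delta$ is small and $j$ is large, the last two terms can be absorbed into the left side. Thus
\begin{equation}\label{drop}
D(t_j)\lesssim\Phi(\eta_j/t_j)-\Phi\big(2/(\eta_jt_j)\big).
\end{equation}

Put $x_j=\log(1/t_j)$ and $l_j=\log(1/D(t_j))$. Then $\inf_jl_j>0$, $x_{j+1}\ge x_j+l_j$ and $\sum_je^{-l_j}=\infty$. The logarithms of the two arguments of $\Phi$ in (\ref{drop}) lie in $[x_j-Cl_j,x_j+Cl_j]$ for a constant $C$. By Lemma \ref{sel}(i), there is a set of indices on which these intervals are disjoint and $\sum D(t_j)=\infty$. But the sum of the right sides of (\ref{drop}) over this set is finite, since $\Phi$ is bounded and monotone. This contradiction proves (H$_m$).\eop

\subsection{Proof of Theorem \ref{t2}}

By Theorem \ref{t1}(i), (H) implies (T). For the converse, we first verify (R). The Gaussian part and the jumps in $\sqrt A\R^n$ contribute to $1+\re\psi(z)$ an amount comparable to $1+\la z,Az\ra$. The contribution of $\mu''$ is bounded. Each $k_v$ is a mixture of indicators of intervals $(0,R)$, and
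$$
\int_0^R(1-\cos rs)\,dr\asymp R\,(R^2s^2\wedge1),
$$
which increases with $|s|$. So the contribution of $\mu'$ is comparable to a function which increases along rays. Hence (R) holds.

We now reduce to a subspace, following the method of \cite{HS12}. Let $W$ be the smallest subspace which contains $\sqrt A\R^n$ and satisfies $\mu(\R^n\setminus W)<\infty$. It exists because the family of such subspaces is closed under finite intersections. By the L\'evy--It\^o decomposition,
$$
X_t=bt+X^{(1)}_t+X^{(2)}_t.
$$
Here $b\perp W$, $X^{(1)}$ is a L\'evy process in $W$ with Gaussian covariance $A$ and L\'evy measure $\mu|_W$, and $X^{(2)}$ is an independent compound Poisson process (possibly zero).

Assume (T). If $b\ne0$, the choice $\theta=b/(t|b|^2)$ gives $D(t)=O(t)$, which contradicts (T). So $b=0$. If $W=\{0\}$, then every point is regular for itself and (H) holds. Suppose that $W\ne\{0\}$. The functions $D$ of $X$ and $X^{(1)}$ differ by $O(t)$, and their exponents differ by a bounded function. By Lemma \ref{sel}(ii), the process $X^{(1)}$ on $W$ satisfies both (T) and (R).

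Next, we show that $X^{(1)}_t$ has a density on $W$ for every $t>0$ (compare \cite[Theorem 27.10]{Sa99}). Realize the jumps governed by $\mu'|_W$ as an independent Poisson point process. By the minimality of $W$, $\mu'(W\setminus H)=\infty$ for every proper subspace $H$ of $W$ containing $\sqrt A\R^n$. Considering $n$ successive subintervals of $[0,t]$, we see that these jumps in $[0,t]$, together with $\sqrt A\R^n$, span $W$ a.s.

Now condition on the times and directions of those jumps which are larger than $\delta$. Their lengths are then independent and have densities. On the event that their directions and $\sqrt A\R^n$ span $W$, the conditional law of $X^{(1)}_t$ is therefore absolutely continuous on $W$. The probability of this event tends to $1$ as $\delta\to0$, which proves the assertion.

By Theorem \ref{t1}, $X^{(1)}$ satisfies (H) on $W$. It also satisfies (H) as a process on $\R^n$, because it never leaves the coset of $W$ in which it starts, and a thin set meets each coset in a thin set. Finally, adding an independent compound Poisson process preserves (H), by Hu and Sun \cite[Theorem 3.1]{HS18}. Hence $X$ satisfies (H).\eop

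\subsection{Proof of Proposition \ref{p1}}

(i) Clearly $D_X\le\min(D_Y,D_Z)$. Conversely, let $W_1$ and $W_2$ be linear functionals of $Y_t$ and $Z_t$ with $E[|W_1+W_2-1|\wedge1]=\varepsilon\le1/6$. By independence and Fubini's theorem, there are constants $c_i$ with $E[|W_i-c_i|\wedge1]\le\varepsilon$. Then $|c_1+c_2-1|\le1/2$, so $|c_i|\ge1/4$ for some $i$. For this $i$ we have $E[|W_i/c_i-1|\wedge1]\le4\varepsilon$.

(ii) Put $a_j=\exp(-4^j)$ for $j\ge1$. Let $S^j$ be independent driftless subordinators with L\'evy densities $a_j^{-1/2}x^{-1}1_{(0,a_j]}(x)$. Then $S^j_t$ has mean $ta_j^{1/2}$ and variance $ta_j^{3/2}/2$. Let $Y$ and $Z$ be the sums of the $S^j$ over even and odd $j$, respectively. Both are driftless self-decomposable subordinators.

Every small $t$ lies in an interval $[a_j^{1/4},a_{j-1}^{1/4}]=[a_j^{1/4},a_j^{1/16}]$. With $\theta=1/(ta_j^{1/2})$, we have
$$
E|\theta S^j_t-1|\le a_j^{1/8},\qquad\sum_{i>j}E[\theta S^i_t]\lesssim a_j,
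$$
and
$$
\sum_{i\le j-2}E[(\theta S^i_t)\wedge1]\le\sum_{i\le j-2}ta_i^{-1/2}\int_0^{a_i}(\theta x\wedge1)\frac{dx}x\lesssim a_j^{1/32}\log(1/a_j).
$$
Using the coordinate of $X=(Y,Z)$ which contains $S^j$, we get $D_X(t)\lesssim a_j^{1/40}\le t^{1/10}$. So (T) fails, and $X$ violates (H) by Theorem \ref{t1}(i).\eop

\subsection{Proof of Proposition \ref{p2}}

The L\'evy measure of $X$ is radially monotone, so Theorem \ref{t2} applies. Let $N$ be a large integer, let $2^{-N-1}<t\le2^{-N}$, and put $\alpha_N=N^{-1}(\log N)^{-q-1}$. Then $\varphi_k-\varphi_{k+1}\asymp\alpha_N$ for $N/2\le k\le2N$, and $\varphi_k-\varphi_{k+1}\lesssim\alpha_N$ for all $k\ge N/2$. We claim that
\begin{equation}\label{ex}
D(t)\asymp\alpha_N(\log N)^2.
\end{equation}

For the upper bound, take $\theta=(1,-\varphi_N)/t$. Then $\la\theta,X_t\ra-1=t^{-1}\sum_k(\varphi_k-\varphi_N)C^k_t$. For $k\le N$, use the first moment or the probability of a jump. For $k>N$, use the variance. This gives
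$$
D(t)\lesssim\sum_{k\le N}\big(|\varphi_k-\varphi_N|\wedge2^{k-N}\big)+\Big(\sum_{k>N}2^{N-k}|\varphi_k-\varphi_N|^2\Big)^{1/2}\lesssim\alpha_N(\log N)^2.
$$

For the lower bound, note that adding an independent symmetric variable to a variable $V$ reduces $E[|V|\wedge1]$ by at most a factor $2$. Also, for symmetric $V$ and a constant $c$, we have $E[|V+c|\wedge1]\ge\frac12E[|V|\wedge1]$. So it suffices to consider $\theta=\theta_1(1,-\varphi)$ with $|\theta_1t-1|\le1/2$ and $\varphi\in\R$. We may moreover keep only the terms $C^k$ with $N-L\le k\le N$, where $L=\lfloor\frac12\log_2N\rfloor$.

The expected number of jumps of these terms by time $t$ is at most $2$. Restricting to the event of exactly one jump, we get
$$
E\big[|\la\theta,X_t\ra-1|\wedge1\big]\gtrsim\sum_{k=N-L}^N\big(|\varphi_k-\varphi|\wedge2^{k-N}\big).
$$
Whatever $\varphi$ is, at least $L/4$ of these indices satisfy $|\varphi_k-\varphi|\gtrsim\alpha_NL$. All of them satisfy $2^{k-N}\ge N^{-1/2}\gtrsim\alpha_NL$. This proves (\ref{ex}).

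By (\ref{ex}), the value of $N$ increases by at least a constant times $\log N$ at each late step of an admissible sequence, and steps of that order are allowed. Hence (T) holds if and only if
$$
\sum_N\alpha_N\log N=\sum_N\frac1{N(\log N)^q}=\infty,
$$
that is, if and only if $q\le1$.

For the remaining assertions, note that $\im\psi(z)=-z_1$ and
$$
\re\psi(z)\asymp\sum_k2^k\big(4^{-k}(z_1\varphi_k+z_2)^2\wedge1\big).
$$
Put $N'=N-\lfloor\log_2(1/\alpha_N)\rfloor$ and $z=2^N(1,-\varphi_{N'})$. Then $|\im\psi(z)|=2^N$, while
$$
\re\psi(z)\lesssim2^{N'}+4^N2^{-N'}\alpha_N^2\lesssim2^N\alpha_N.
$$
So an increasing function $f$ satisfying the inequality in (\ref{rao}) has $1/f(2^N)\lesssim\alpha_N$. Since $\sum_N\alpha_N<\infty$, the integral in (\ref{rao}) converges. Thus (\ref{rao}) fails.

Finally, fix $\theta\ne0$. For large $k$ we have $|\theta_1\varphi_k+\theta_2|\ge c_\theta(\log k)^{-q}$ with $c_\theta>0$. Hence $\re\psi(r\theta)\ge|r|/\log|r|$ for large $|r|$, while $|\im\psi(r\theta)|\le|\theta_1r|$. So $\la\theta,X\ra$ has transition densities and satisfies (\ref{rao}) with $f(r)=C\log(er)$. By Rao's theorem, it satisfies (H).\eop

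\begin{thebibliography}{99}

\bibitem{B96} J. Bertoin, {\it L\'evy Processes}, Cambridge University Press, 1996.

\bibitem{BG68} R.M. Blumenthal, R.K. Getoor, {\it Markov Processes and Potential Theory}, Academic Press, 1968.

\bibitem{Br71} J. Bretagnolle, R\'esultats de Kesten sur les processus \`a accroissements ind\'ependants, S\'eminaire de Probabilit\'es V, Lecture Notes in Math. 191, Springer, 1971, 21--36.

\bibitem{F75} G. Forst, The definition of energy in non-symmetric translation invariant Dirichlet spaces, Math. Ann. 216 (1975) 165--172.

\bibitem{HS12} Z.-C. Hu, W. Sun, Hunt's hypothesis (H) and Getoor's conjecture for L\'evy processes, Stochastic Process. Appl. 122 (2012) 2319--2328.

\bibitem{HS16} Z.-C. Hu, W. Sun, Further study on Hunt's hypothesis (H) for L\'evy processes, Sci. China Math. 59 (2016) 2205--2226.

\bibitem{HS18} Z.-C. Hu, W. Sun, Hunt's hypothesis (H) for the sum of two independent L\'evy processes, Commun. Math. Stat. 6 (2018) 227--247.

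\bibitem{HS21} Z.-C. Hu, W. Sun, Hunt's hypothesis (H) for Markov processes: survey and beyond, Acta Math. Sin. (Engl. Ser.) 37 (2021) 491--508.

\bibitem{HSZ15} Z.-C. Hu, W. Sun, J. Zhang, New results on Hunt's hypothesis (H) for L\'evy processes, Potential Anal. 42 (2015) 585--605.

\bibitem{Ka76} M. Kanda, Two theorems on capacity for Markov processes with stationary independent increments, Z. Wahrsch. verw. Gebiete 35 (1976) 159--165.

\bibitem{Ka78} M. Kanda, Characterization of semipolar sets for processes with stationary independent increments, Z. Wahrsch. verw. Gebiete 42 (1978) 141--154.

\bibitem{Ke69} H. Kesten, Hitting probabilities of single points for processes with stationary independent increments, Mem. Amer. Math. Soc. 93 (1969).

\bibitem{MS93} S.J. Montgomery-Smith, Comparison of sums of independent identically distributed random vectors, Probab. Math. Statist. 14 (1993) 281--285.

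\bibitem{R88} M. Rao, Hunt's hypothesis for L\'evy processes, Proc. Amer. Math. Soc. 104 (1988) 621--624.

\bibitem{Sa99} K. Sato, {\it L\'evy Processes and Infinitely Divisible Distributions}, Cambridge University Press, 1999.

\bibitem{S26a} W. Sun, Counterexamples to the pure-jump formulation of Getoor's conjecture, arXiv:2612.00628, 2026.

\bibitem{S26b} W. Sun, Hunt's hypothesis for subordinators between two powers and for independent sums, arXiv:2612.04954, 2026.

\end{thebibliography}

\end{document}
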